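\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[textwidth=14cm]{geometry}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\inter}{int}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\bA}{\bm{A}}
\newcommand{\bM}{\bm{M}}
\newcommand{\bN}{\bm{N}}
\newcommand{\ba}{\bm{a}}
\newcommand{\bb}{\bm{b}}
\newcommand{\bg}{\bm{g}}
\newcommand{\bw}{\bm{w}}
\newcommand{\bx}{\bm{x}}
\newcommand{\by}{\bm{y}}
\newcommand{\bnu}{\bm{\nu}}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{Polyhedra With Restricted Subdeterminants\\ Have Quadratic Diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

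\begin{document}
\maketitle

\begin{abstract}
We prove that a polyhedron $\{\bx\in\R^n:\bA\bx\le\bb\}$ has diameter at most $9\Delta n^2$ if $\bA$ is an integer matrix of rank $n$ whose $n\times n$ subdeterminants are at most $\Delta$ in absolute value. The right-hand side is arbitrary. The bound is optimal up to a constant factor for each fixed $\Delta$, and also for each fixed $n\ge2$. In particular, the largest diameter of a totally unimodular polyhedron is $\Theta(n^2)$, where the best bound previously known to us was $O(n^3\log n)$. The result follows from a sharp inequality between the diameter of an arbitrary polyhedron and a condition number of its feasible bases. We also show that the diameter is quadratic whenever the subdeterminants take boundedly many values, however large these are. This covers all evaluations of polynomial matrices with subdeterminants in a fixed finite set.
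\end{abstract}

\section{Introduction}

Let $\bA\in\R^{m\times n}$ have rank $n$, and suppose that $P=\{\bx\in\R^n:\bA\bx\le\bb\}$ is non-empty. The \emph{diameter} $\diam(P)$ is the largest distance between two vertices in the graph formed by the vertices and edges of $P$. No simplex method can guarantee fewer pivots than this. The Hirsch bound $m-n$ is false \cite{KW,Santos}, and the general upper bound of Kalai and Kleitman \cite{KK} is quasi-polynomial. Polynomial bounds are known when the subdeterminants of $\bA$ are restricted. We study two questions about this situation.
\begin{enumerate}
\item How large can $\diam(P)$ be if $\bA$ is integral and its subdeterminants are bounded by $\Delta$?
\item Can $\diam(P)$ be bounded in terms of $n$ and the number of distinct subdeterminants, regardless of their size?
\end{enumerate}
Dyer and Frieze \cite{DF} gave the first polynomial bound for totally unimodular matrices. Bonifas, Di Summa, Eisenbrand, H\"ahnle and Niemeier \cite{BDEHN} proved the bound $O(\Delta^2n^4\log(n\Delta))$ when all subdeterminants are at most $\Delta$ in absolute value. Dadush and H\"ahnle \cite{DH} improved this to $O(\Delta^2n^3\log(n\Delta))$. From below, Balinski \cite{Balinski} found totally unimodular polyhedra of diameter about $n^2/4$. So the exponent of $n$ in Question~1 was known to lie between two and three. We show that it is two, and that no logarithmic factor is needed.

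Question~2 comes from the work of Celaya, Kuhlmann and Weismantel \cite{CKW}. They consider matrices over $\Z[x]$ whose subdeterminants lie in a prescribed finite set $S$, and call them \emph{totally $S$-modular}. Evaluating such a matrix at a large integer gives few distinct subdeterminants, but large ones. We show that the diameter is quadratic uniformly over all evaluations.

The central algorithmic question in this area is whether integer programs with bounded subdeterminants can be solved in polynomial time. The answer is yes for $\Delta\le2$ \cite{AWZ}, and the general case is open \cite{Fiorini}. We do not settle that question. Our results concern the linear relaxations of these programs.

All our upper bounds go through one parameter. A \emph{basis} is a set $B\subseteq[m]$ of $n$ row indices such that the submatrix $\bA_B$ is invertible. It is \emph{feasible} if $\bA_B^{-1}\bb_B\in P$.

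\begin{definition}\label{def_beta}
Let $\|\cdot\|_1$ denote the largest $\ell_1$-norm of a column of a matrix. For a non-empty family $\T$ of bases, set
\[
\beta(\T):=\max_{B,B'\in\T}\bigl\|\bA_{B'}\bA_B^{-1}\bigr\|_1 .
\]
We write $\beta(P)$ when $\T$ is the family of feasible bases of $P$.
\end{definition}

Taking $B=B'$ shows that $\beta(\T)\ge1$. At a non-degenerate vertex, the columns of $-\bA_B^{-1}$ are the edge directions. Thus $\beta(P)$ measures how long an edge direction at one vertex can be in the slack coordinates of another vertex.

Section~\ref{sec_body} introduces the convex body on which the proof rests. The results are stated in Section~\ref{sec_results}, and Section~\ref{sec_tools} collects the tools. We prove the upper bounds for Question~1 in Section~\ref{sec_diameter} and answer Question~2 in Section~\ref{sec_values}. Section~\ref{sec_lower} contains the lower bounds. Throughout we assume $n\ge2$, as the case $n=1$ is trivial.

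\section{Choosing a Convex Body}\label{sec_body}

The proofs in \cite{BDEHN,DH} measure the normal cones of $P$ in the Euclidean norm. We replace the Euclidean ball by a polytope built from the cones themselves.

Let $\ba_1,\dots,\ba_m$ be the rows of $\bA$, viewed as vectors in $\R^n$. For $I\subseteq[m]$ put $C_I:=\cone(\ba_i:i\in I)$, and let $\Sigma:=C_{[m]}$. A \emph{triangulation} of $\bA$ is a family $\T$ of bases such that the cones $C_B$ with $B\in\T$ cover $\Sigma$, and $C_B\cap C_{B'}=C_{B\cap B'}$ for all $B,B'\in\T$. Two members of $\T$ are \emph{adjacent} if they share $n-1$ indices. We write $\diam(\T)$ for the diameter of the resulting graph.

For $i\in B\in\T$, the cone $W_{B,i}:=C_{B\setminus i}$ is a \emph{wall}. A wall either lies in a supporting hyperplane of $\Sigma$ or is shared by exactly two cones of $\T$, one on each side. In the second case we call it \emph{interior}. Let $\bg_{B,i}$ be the column of $\bA_B^{-1}$ indexed by $i$. It is orthogonal to $W_{B,i}$ and satisfies $\langle\bg_{B,i},\ba_i\rangle=1$.

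Which body should we use? It should reach far into every cone, and it should be narrow across every wall. We take the convex hull of the parallelepipeds spanned by the bases:
\[
Z_B:=\sum_{i\in B}[\bm0,\ba_i],\qquad K:=\conv\bigcup_{B\in\T}Z_B,\qquad h(\bnu):=\max_{\bx\in K}\langle\bnu,\bx\rangle .
\]
Then $K$ is a full-dimensional polytope with $\bm0\in K\subseteq\Sigma$. In particular $h\ge0$.

\begin{lemma}\label{lem_body}
Let $B\in\T$.
\begin{enumerate}
\item For every $\bnu\in\R^n$ we have $\sum_{i\in B}\max\{0,\langle\bnu,\ba_i\rangle\}\le h(\bnu)$.
\item For every $i\in B$ and $\bx\in K$ we have $|\langle\bg_{B,i},\bx\rangle|\le\beta(\T)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The sum in (1) is the maximum of $\langle\bnu,\cdot\rangle$ over $Z_B\subseteq K$. For (2) it suffices by convexity to take $\bx\in Z_{B'}$ with $B'\in\T$. Then $|\langle\bg_{B,i},\bx\rangle|\le\sum_{j\in B'}|\langle\bg_{B,i},\ba_j\rangle|$, which is the $\ell_1$-norm of a column of $\bA_{B'}\bA_B^{-1}$.
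\end{proof}

\section{Results}\label{sec_results}

Our main inequality holds for real matrices and involves neither $m$ nor the size of $\bb$.

\begin{theorem}\label{thm_main}
Every triangulation $\T$ of $\bA$ satisfies $\diam(\T)\le9n\,\beta(\T)$. Consequently,
\[
\diam(P)\le9n\,\beta(P).
\]
\end{theorem}

We call an integer matrix of rank $n$ with $n$ columns \emph{$\Delta$-modular} if all its $n\times n$ subdeterminants are at most $\Delta$ in absolute value. Smaller subdeterminants are not restricted.

\begin{theorem}\label{thm_delta}
If $\bA$ is $\Delta$-modular, then for every $\bb\in\R^m$ with $P\ne\emptyset$,
\[
\diam(P)\le9\,\Delta\,n\cdot\min\{n,\,m-n+1\}.
\]
\end{theorem}

The next theorem shows that both bounds are sharp. Its first part is due to Balinski \cite{Balinski}.

\begin{theorem}\label{thm_lower}
Let $n\ge2$, $\Delta\ge1$ and $q\ge2$ be integers. In $\R^n$ there exist
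\begin{enumerate}
\item a polyhedron with a totally unimodular constraint matrix and diameter at least $\lfloor(n-1)^2/4\rfloor$,
\item a polyhedron with a $\Delta$-modular constraint matrix and diameter at least $(n-1)\Delta-1$, and
\item a polytope $P$ with $\beta(P)\le q$ and diameter at least $\lfloor n/2\rfloor\,q$.
\end{enumerate}
\end{theorem}

Theorems~\ref{thm_delta} and~\ref{thm_lower} answer Question~1 up to a constant factor when either parameter is fixed.

\begin{corollary}\label{cor_order}
The largest diameter of a polyhedron in $\R^n$ with a $\Delta$-modular constraint matrix is $\Theta(n^2)$ for each fixed $\Delta$, and $\Theta(\Delta)$ for each fixed $n\ge2$.
\end{corollary}

The last two statements answer Question~2.

\begin{theorem}\label{thm_values}
For every $k\ge1$ there is a constant $c_k$ with the following property. If the non-zero $n\times n$ subdeterminants of the real matrix $\bA$ take at most $k$ absolute values, then $\diam(P)\le c_kn^2$.
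\end{theorem}

\begin{corollary}\label{cor_poly}
Let $S\subseteq\Z[x]$ be finite. There is a constant $c$, depending only on $|S|$, such that $\diam(P)\le cn^2$ whenever $\bA=\bM(a)$ has rank $n$, where $\bM$ is totally $S$-modular and $a\in\R$. For $S=\pm\{0,1,x,x+1,2x+1\}$ one can take $c=27$.
\end{corollary}

We now compare these statements with earlier work. Theorem~\ref{thm_delta} improves the bound of \cite{DH} by a factor of order $n\Delta\log(n\Delta)$, under a weaker hypothesis. Ekbatani, Natura and V\'egh \cite{ENV} proved the bound $O(n^3(m-n)\kappa\log(\kappa+m))$, where $\kappa$ is the largest absolute entry of $\bA\bA_B^{-1}$ over all bases $B$. The proof of Theorem~\ref{thm_delta} gives $9\kappa n\min\{n,m-n+1\}$. Narayanan, Shah and Srivastava \cite{NSS} obtained a bound whose explicit dependence on $n$ is quadratic, but it involves the subdeterminants of the augmented matrix $(\bA\;\bb)$. Even for dual network flow polyhedra, the bound of Borgwardt, Finhold and Hemmecke \cite{BFH} is cubic in the number of nodes for dense graphs.

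The proof of Theorem~\ref{thm_main} builds on two known ideas. Growing a ball of normal cones by means of an isoperimetric inequality is the method of \cite{BDEHN}. Counting the walls crossed by a random segment is the shadow method, used for diameter bounds in \cite{BR,DH}. We add the body $K$, which improves the polynomial factors, and a way to combine the two methods, which removes the logarithm. We grow a ball around each of two given vertices, and stop as soon as its perimeter is at most $2n$ times its volume. At that moment the balls may still be exponentially small and far apart. Their small perimeter is nevertheless enough to make a random segment between them cross few walls.

\section{Tools}\label{sec_tools}

\subsection{From Polyhedra to Triangulations}

The following reduction is standard.

\begin{lemma}\label{lem_perturb}
There is a triangulation $\T$ of $\bA$ that consists of feasible bases of $P$ and satisfies $\diam(P)\le\diam(\T)$.
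\end{lemma}
\begin{proof}
Replace $\bb$ by $\bb+(\varepsilon,\varepsilon^2,\dots,\varepsilon^m)^\top$ for a sufficiently small $\varepsilon>0$. The new polyhedron is non-empty, and each of its vertices has exactly $n$ tight constraints. Its normal cones therefore form a triangulation $\T$. Letting $\varepsilon\to0$ shows that each $B\in\T$ is feasible for $P$, and so determines a vertex of $P$.

Every vertex $\bm v$ of $P$ arises in this way. Indeed, choose an objective vector whose unique maximizer over $P$ is $\bm v$. It lies in some $C_B$ with $B\in\T$, and this basis is optimal. Finally, the vertices of two adjacent bases share $n-1$ linearly independent tight constraints, so they are equal or joined by an edge.
\end{proof}

From now on we fix a triangulation $\T$, write $\beta:=\beta(\T)$, and use the body $K$ of Section~\ref{sec_body}.

\subsection{Perimeter}

A \emph{polyhedral set} is a non-empty finite union of full-dimensional polytopes. Let $\sigma$ denote $(n-1)$-dimensional Euclidean area. The boundary of a polyhedral set $V$ is a finite union of $(n-1)$-dimensional polytopes, and has an outer unit normal $\bnu$ at $\sigma$-almost every point. We define
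\[
\Per(V):=\int_{\partial V}h(\bnu)\,d\sigma .
\]
This quantity is invariant under translations, and $\Per(\lambda V)=\lambda^{n-1}\Per(V)$ for $\lambda>0$. We use the following classical consequence of the Brunn--Minkowski inequality; see \cite{Gardner}. It holds for every convex body $K$, symmetric or not.

\begin{lemma}[Wulff's isoperimetric inequality]\label{lem_wulff}
Every polyhedral set $V$ satisfies
\[
\Per(V)\ge n\,\vol(V)^{1-1/n}\vol(K)^{1/n}.
\]
\end{lemma}

On $\partial K$ we have $h(\bnu)=\langle\bnu,\bx\rangle$. Splitting $K\cap C_B$ into pyramids with apex $\bm0$ therefore gives
\begin{equation}\label{eq_pyramid}
\int_{\partial K\cap\inter C_B}h(\bnu)\,d\sigma=n\vol(K\cap C_B)\qquad\text{for all }B\in\T.
\end{equation}

\subsection{The Walls Inside a Set}

For a measurable set $E\subseteq\R^n$ and $i\in B\in\T$, define
\[
\omega_{B,i}(E):=\frac{\sigma(E\cap W_{B,i})}{\|\bg_{B,i}\|_2}.
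\]
For any vector $\bm u$, the cylinder $(E\cap W_{B,i})+[\bm0,\bm u]$ then has volume $|\langle\bg_{B,i},\bm u\rangle|\,\omega_{B,i}(E)$. The next lemma bounds the walls inside a set by the boundary of that set. Both halves of the main proof use it.

\begin{lemma}\label{lem_walls}
For every polyhedral set $V$ and every $B\in\T$,
\[
\sum_{i\in B}\omega_{B,i}(\inter V)\le\int_{\partial V\cap\inter C_B}h(\bnu)\,d\sigma .
\]
In particular, $\sum_{B\in\T}\sum_{i\in B}\omega_{B,i}(\inter V)\le\Per(V)$.
\end{lemma}
\begin{proof}
Fix $i\in B$. Let $\bw\in\inter V$ lie in the relative interior of $W_{B,i}$. The open ray $\{\bw+s\ba_i:s>0\}$ is contained in $\inter C_B$, and it meets $\partial V$ because $V$ is bounded. For almost every $\bw$, the first point at which it does so has an outer normal $\bnu$ with $\langle\bnu,\ba_i\rangle>0$.

Now project along $\ba_i$ onto the hyperplane spanned by $W_{B,i}$. By comparing cylinder volumes, a flat piece $F$ of $\partial V\cap C_B$ with normal $\bnu$ is mapped to a set of $\omega_{B,i}$-measure $|\langle\bnu,\ba_i\rangle|\,\sigma(F)$. The images of the pieces with $\langle\bnu,\ba_i\rangle>0$ cover almost all of $W_{B,i}\cap\inter V$. Hence
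\[
\omega_{B,i}(\inter V)\le\int_{\partial V\cap\inter C_B}\max\{0,\langle\bnu,\ba_i\rangle\}\,d\sigma .
\]
Summing over $i\in B$ and applying Lemma~\ref{lem_body}(1) proves the first claim. The second follows because $h\ge0$ and the cones have disjoint interiors.
\end{proof}

\section{The Diameter Problem}\label{sec_diameter}

\subsection{Growing a Ball}

Fix $B_0\in\T$, and let $d(B)$ be the distance from $B_0$ to $B$ in the graph of $\T$. For $k\ge0$ define the polyhedral set
\[
U_k:=\bigcup_{B\in\T,\ d(B)\le k}(K\cap C_B).
\]

\begin{lemma}\label{lem_ball}
There is an index $k\le\frac{2}{\ln2}\,n\beta$ such that $\Per(U_k)\le2n\vol(U_k)$.
\end{lemma}
\begin{proof}
Write $v_k:=\vol(U_k)$. Up to a null set, $\partial U_k$ consists of three parts.

The first part lies in $\partial K$ and in the interiors of the cones with $d(B)\le k$. By \eqref{eq_pyramid} it contributes $nv_k$ to $\Per(U_k)$.

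The second part lies in walls that are not interior. There the outer normal $\bnu$ satisfies $\langle\bnu,\bx\rangle\le0$ on $\Sigma\supseteq K$. So $h(\bnu)=0$, and this part contributes nothing.

The third part consists of the sets $K\cap W_{B,i}$, where $d(B)=k+1$ and the cone on the other side of $W_{B,i}$ is at distance $k$. Denote its contribution by $p_k$, so that
\begin{equation}\label{eq_split}
\Per(U_k)=nv_k+p_k.
\end{equation}
On such a wall the outer normal is $\bg_{B,i}/\|\bg_{B,i}\|_2$. The wall therefore contributes $h(\bg_{B,i})\,\omega_{B,i}(K)$, and $h(\bg_{B,i})\le\beta$ by Lemma~\ref{lem_body}(2). The body $K$ has points strictly on both sides of an interior wall, so $\omega_{B,i}(K)=\omega_{B,i}(\inter K)$. By Lemma~\ref{lem_walls} for $V=K$ and by \eqref{eq_pyramid}, all these walls of one cone $C_B$ together contribute at most $n\beta\vol(K\cap C_B)$. Summing over the cones with $d(B)=k+1$ gives
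\begin{equation}\label{eq_layer}
p_k\le n\beta\,(v_{k+1}-v_k).
\end{equation}

We measure progress by $r_k:=(v_k/\vol(K))^{1/n}\le1$. By Lemma~\ref{lem_body}(2), the body $K$ lies in the parallelepiped $\{\bx:|\langle\bg_{B_0,i},\bx\rangle|\le\beta\text{ for all }i\in B_0\}$, which has volume $(2\beta)^n\vol(Z_{B_0})$. Since $Z_{B_0}\subseteq U_0$, we get
\[
r_k\ge r_0\ge\frac1{2\beta}\qquad\text{for all }k.
\]

Suppose that $p_k>nv_k$. Then \eqref{eq_split} and Lemma~\ref{lem_wulff} give $2p_k\ge\Per(U_k)\ge nv_k/r_k$. Together with \eqref{eq_layer} this yields
\[
\frac{v_{k+1}}{v_k}\ge1+u,\qquad\text{where }u:=\frac1{2\beta r_k}\le1.
\]
For $u\in[0,1]$ we have $(1+u)^{1/n}\ge1+\frac1n\ln(1+u)\ge1+\frac{u\ln2}{n}$. Hence
\[
r_{k+1}\ge r_k+\frac{\ln2}{2n\beta}.
\]
As $r_k$ never exceeds $1$, the first index $k$ with $p_k\le nv_k$ is at most $2n\beta/\ln2$. By \eqref{eq_split}, this index has the required property.
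\end{proof}

\subsection{Joining Two Balls}

\begin{lemma}\label{lem_segment}
Let $V\subseteq K$ be a polyhedral set, let $\by\in K$, and let $\bx$ be uniformly distributed in $V$. The expected number of interior walls that meet the segment from $\bx$ to $(\bx+\by)/2$ is at most
\[
\beta\ln2\cdot\frac{\Per(V)}{\vol(V)}.
\]
\end{lemma}
\begin{proof}
For $t\in[0,\frac12]$ put $V_t:=(1-t)V+t\by$. Fix $i\in B\in\T$. If $\bx\in\inter V$ and its segment meets $W_{B,i}$, then
\[
\bx=\frac{\bw-t\by}{1-t}\qquad\text{for some }t\in[0,\tfrac12]\text{ and }\bw\in W_{B,i}\cap\inter V_t .
\]
The map $(\bw,t)\mapsto\bx$ stretches the wall by the factor $(1-t)^{-1}$, and its derivative with respect to $t$ is $(\bx-\by)/(1-t)$. So its Jacobian with respect to $d\omega_{B,i}\,dt$ is
\[
(1-t)^{-n}\,|\langle\bg_{B,i},\bx-\by\rangle|\le2\beta\,(1-t)^{-n},
\]
where we used $\bx,\by\in K$ and Lemma~\ref{lem_body}(2). The probability that the segment meets $W_{B,i}$ is therefore at most
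\[
\frac{2\beta}{\vol(V)}\int_0^{1/2}(1-t)^{-n}\,\omega_{B,i}(\inter V_t)\,dt.
\]
We sum over all pairs $(B,i)$. By Lemma~\ref{lem_walls}, the sum of the terms $\omega_{B,i}(\inter V_t)$ is at most $\Per(V_t)=(1-t)^{n-1}\Per(V)$. Thus the sum of the probabilities is at most
\[
2\beta\,\frac{\Per(V)}{\vol(V)}\int_0^{1/2}\frac{dt}{1-t}=2\beta\ln2\cdot\frac{\Per(V)}{\vol(V)}.
\]
Each interior wall belongs to two pairs $(B,i)$, and the claim follows.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm_main} and~\ref{thm_delta}}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Let $B_0,B_0'\in\T$. Apply Lemma~\ref{lem_ball} to each of them, and call the resulting sets $U$ and $U'$. Choose $\bx\in U$ and $\bx'\in U'$ independently and uniformly at random.

Almost surely, $\bx$ and $\bx'$ lie in the interiors of cones $C_B$ and $C_{B'}$ of $\T$. The basis $B$ is within distance $2n\beta/\ln2$ of $B_0$, and the same holds for $B'$ and $B_0'$. Since $\Sigma$ is convex, the segment $[\bx,\bx']$ lies in its interior. Almost surely, the segment also avoids every face of dimension at most $n-2$ of every cone. The cones it visits then form a walk from $B$ to $B'$, with one step for each interior wall that it meets.

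Condition on $\bx'$ and apply Lemma~\ref{lem_segment} with $V=U$. Since $\Per(U)\le2n\vol(U)$, the half of the segment that starts at $\bx$ meets at most $2n\beta\ln2$ interior walls in expectation. By symmetry, so does the other half. Hence some outcome gives a walk from $B_0$ to $B_0'$ of length at most
\[
\Bigl(\frac4{\ln2}+4\ln2\Bigr)n\beta<9n\beta .
\]
This proves the first claim. For the second, take $\T$ from Lemma~\ref{lem_perturb} and note that $\beta(\T)\le\beta(P)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_delta}]
By Cramer's rule, each entry of $\bA\bA_B^{-1}$ is zero or, up to sign, a quotient of two non-zero $n\times n$ subdeterminants of $\bA$. So it is at most $\Delta$ in absolute value. The column indexed by $i$ vanishes on the $n-1$ rows in $B\setminus i$. A column of $\bA_{B'}\bA_B^{-1}$ thus has at most $\min\{n,m-n+1\}$ non-zero entries. Hence $\beta(P)\le\Delta\min\{n,m-n+1\}$, and Theorem~\ref{thm_main} applies.
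\end{proof}

\section{A Connection to Polynomial Matrices}\label{sec_values}

Theorem~\ref{thm_main} holds for all triangulations, including those that do not come from a polyhedron. This allows us to change the matrix while keeping the triangulation. We use the fact that the triangulations of a vector configuration depend only on its oriented matroid \cite[Section~4.1]{DRS}. Explicitly, if corresponding $n\times n$ subdeterminants of $\bA$ and $\tilde{\bA}$ have the same sign in $\{0,\pm1\}$, then the two matrices have the same triangulations.

\begin{lemma}\label{lem_replace}
Let $\tilde{\bA}$ be as above, and suppose that the quotient of any two of its non-zero $n\times n$ subdeterminants is at most $\rho$ in absolute value. Then $\diam(P)\le9\rho n^2$.
\end{lemma}
\begin{proof}
The family $\T$ of Lemma~\ref{lem_perturb} is also a triangulation of $\tilde{\bA}$, with the same graph. Computed with respect to $\tilde{\bA}$, it satisfies $\beta(\T)\le n\rho$ by Cramer's rule. Now apply Theorem~\ref{thm_main}.
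\end{proof}

\subsection{Proof of Theorem~\ref{thm_values}}

We construct $\tilde{\bA}$ by substituting new values for the subdeterminants, in the spirit of the variable substitutions in \cite{CKW}. As in that paper, the Desnanot--Jacobi identity is the main tool. For a square matrix $\bm Q$, rows $i<i'$ and columns $j<j'$, it states that
\begin{equation}\label{eq_dj}
\det\bm Q\cdot\det\bm Q^{ii',jj'}=\det\bm Q^{i,j}\det\bm Q^{i',j'}-\det\bm Q^{i,j'}\det\bm Q^{i',j}.
\end{equation}
Here superscripts list the deleted rows and columns, and the empty matrix has determinant $1$.

\begin{proof}[Proof of Theorem~\ref{thm_values}]
Consider equations in unknowns $z_1,\dots,z_k$ of the form
\begin{equation}\label{eq_shape}
\epsilon_1z_{\ell_1}z_{\ell_2}+\epsilon_2z_{\ell_3}z_{\ell_4}+\epsilon_3z_{\ell_5}z_{\ell_6}=0,\qquad\epsilon_1,\epsilon_2,\epsilon_3\in\{0,\pm1\}.
\end{equation}
There are finitely many such equations, and hence finitely many sets of them. For each set that has a solution in positive real numbers, fix one such solution. Let $\rho_k$ be the largest quotient $z_\ell/z_{\ell'}$ that occurs in one of the fixed solutions. It depends only on $k$.

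Fix a basis $B$. Multiplying $\bA$ on the right by $\bA_B^{-1}$ does not change the graph of $P$ or the number of distinct absolute subdeterminants of order $n$. So we may assume that $\bA_B$ is the identity matrix. Let $\bN$ consist of the remaining rows. Up to signs that depend only on position, the $n\times n$ subdeterminants of $\bA$ are the subdeterminants of $\bN$ of all orders, including the empty one. Thus there are positive numbers $s_1=1,s_2,\dots,s_k$ such that
\[
\det\bN_{I,J}=\epsilon(I,J)\,s_{\ell(I,J)}\qquad\text{with }\epsilon(I,J)\in\{0,\pm1\}
\]
whenever $|I|=|J|$. We take $\ell(\emptyset,\emptyset)=1$. Each instance of \eqref{eq_dj} for a submatrix of $\bN$ is an equation of the form \eqref{eq_shape} satisfied by $(s_1,\dots,s_k)$. Let $(z_1,\dots,z_k)$ be the solution that we fixed for the set of all these equations. By homogeneity we may scale it so that $z_1=1$.

Define $\tilde{\bN}$ by $\tilde{\bN}_{i,j}:=\epsilon(i,j)\,z_{\ell(i,j)}$. We claim that
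\begin{equation}\label{eq_claim}
\det\tilde{\bN}_{I,J}=\epsilon(I,J)\,z_{\ell(I,J)}\qquad\text{whenever }|I|=|J|.
\end{equation}
We use induction on $t=|I|$. The claim is clear for $t\le1$, so let $t\ge2$. If all subdeterminants of order $t-2$ of $\bN_{I,J}$ vanish, then by induction so do those of $\tilde{\bN}_{I,J}$, and both sides of \eqref{eq_claim} are zero. Otherwise, choose $i,i',j,j'$ such that deleting these rows and columns from $\bN_{I,J}$ leaves an invertible matrix. Compare \eqref{eq_dj} for $\tilde{\bN}_{I,J}$ with the equation for $z$ that comes from \eqref{eq_dj} for $\bN_{I,J}$. By induction, the five smaller subdeterminants agree in the two equations, and the one of order $t-2$ is non-zero. Dividing by it gives \eqref{eq_claim}.

Let $\tilde{\bA}$ arise from $\bA$ by replacing $\bN$ with $\tilde{\bN}$. By \eqref{eq_claim}, Lemma~\ref{lem_replace} applies with $\rho=\rho_k$. So we can take $c_k=9\rho_k$.
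\end{proof}

\subsection{Proof of Corollary~\ref{cor_poly}}

The subdeterminants of $\bM(a)$ take at most $|S|$ values, so the first claim follows from Theorem~\ref{thm_values}. Now let $S=\pm\{0,1,x,x+1,2x+1\}$. The signs of these forms at $a$ depend only on the position of $a$ relative to the roots $-1$, $-\frac12$ and $0$. They therefore agree with the signs at some
\[
a'\in\{-2,\,-1,\,-\tfrac23,\,-\tfrac12,\,-\tfrac13,\,0,\,1\}.
\]
At each of these seven points, the non-zero absolute values of the forms differ by a factor of at most $3$. Apply Lemma~\ref{lem_replace} with $\tilde{\bA}=\bM(a')$ and $\rho=3$.\qed

\section{Lower Bounds}\label{sec_lower}

\begin{proof}[Proof of Theorem~\ref{thm_lower}]
(1) We include a short argument for Balinski's bound. Let $s=1+\lfloor(n-1)/2\rfloor$ and $t=n+1-s$. Consider the system
\[
u_i+v_j\le-ij\qquad(i\in[s],\ j\in[t]),
\]
where $v_t$ is fixed to $0$. It has $n$ variables, and its matrix is totally unimodular. If $i<i'$ and $j<j'$, then the constraints $(i,j')$ and $(i',j)$ cannot both be tight, because $-ij'-i'j>-ij-i'j'$. So the tight constraints at a feasible point form a chain in the grid $[s]\times[t]$. At a vertex there are at least $n=s+t-1$ of them, so they form a monotone lattice path from $(1,1)$ to $(s,t)$.

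The paths of two adjacent vertices differ in one grid point, so the areas below them differ by one. The two paths along the border of the grid belong to the feasible points $u_i=-it$, $v_j=t-j$ and $u_i=s(1-t)-i$, $v_j=s(t-j)$. Their areas differ by $(s-1)(t-1)=\lfloor(n-1)^2/4\rfloor$.

(2) In the variables $z,x_1,\dots,x_{n-1}$, consider the system
\[
x_i+tz\le t^2+\frac{ti}{n}\qquad(i\in[n-1],\ t=0,1,\dots,\Delta).
\]
A basis contains two constraints for one index $i$, say with parameters $t$ and $t'$, and one constraint for each other index. Its determinant is $\pm(t-t')$, so the matrix is $\Delta$-modular.

The system reads $x_i\le f_i(z)$, where $f_i$ is concave and piecewise linear with breakpoints $2t+1+i/n$ for $0\le t<\Delta$. These $(n-1)\Delta$ breakpoints are distinct. Every bounded face lies on the curve $z\mapsto(z,f_1(z),\dots,f_{n-1}(z))$, since a face containing a point with $x_i<f_i(z)$ is unbounded. The graph of the polyhedron is therefore a path with one vertex for each breakpoint.

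(3) Describe a regular $2q$-gon using unit normals. Its diameter is $q$. Each feasible basis has determinant $\pm\sin(\pi/q)$, and all $2\times2$ subdeterminants are at most $1$ in absolute value. So its parameter $\beta$ is at most $2/\sin(\pi/q)\le q$. Let $P$ be the product of $\lfloor n/2\rfloor$ such polygons, and of a segment if $n$ is odd. Diameters add under products. The matrices $\bA_{B'}\bA_B^{-1}$ are block diagonal, so $\beta(P)\le q$.
\end{proof}

\section{Open Directions}

When $n$ and $\Delta$ both grow, our bounds for $\Delta$-modular matrices are $\Omega(n^2+n\Delta)$ and $O(n^2\Delta)$. We expect the lower bound to be the truth. The quadratic example in Section~\ref{sec_lower} is unbounded, and we do not know whether a totally unimodular polytope can have quadratic diameter.

The paths in Theorem~\ref{thm_main} need not improve a given objective function at each step. The proof also does not find them efficiently, because the sets $U_k$ may consist of exponentially many cones. It would be interesting to know whether monotone paths of length $O(n\beta)$ always exist, and whether a pivot rule can follow them.

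Finally, the constant $c_k$ in Theorem~\ref{thm_values} comes from a finiteness argument. Theorem~\ref{thm_lower}(2) shows that it must grow with $k$, and we ask whether it can be taken polynomial in $k$.

\end{document}
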